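\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Span}{{\rm Span}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Lie}{{\rm Lie}\,}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Card}{{\rm Card}\,}
\newcommand{\dd}{{\rm d}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Irrationality exponents of linear forms in logarithms with algebraic coefficients}
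\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the irrationality exponent of $\beta_0+\beta_1\log\alpha_1+\ldots+\beta_n\log\alpha_n$ is bounded independently of the algebraic coefficients $\beta_k$, whatever their degrees. It is at most $n+3$ if the $\alpha_k$ are rational, and at most $r+3$ if they are algebraic and their conjugates generate a group of rank $r$. This follows from a lower bound for integer linear forms in such numbers, which is best possible when the numbers are real and the form also involves a basis of a real field of definition. The proof uses an interpolation determinant on the torus $\calO\otimes\mathbb{G}_m$, where $\calO$ is a ring of algebraic integers.
\end{abstract}

\section{Introduction}

This article deals with rational approximation to the numbers
\begin{equation}\label{eqxi}
\xi=\beta_0+\beta_1\log\alpha_1+\ldots+\beta_n\log\alpha_n ,
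\end{equation}
where the $\alpha_k\neq0$ and the $\beta_k$ are algebraic, and any determinations of the logarithms are allowed. When $\xi$ is real and irrational, its irrationality exponent $\mu(\xi)$ is the supremum of those $\nu$ for which $|\xi-p/q|<q^{-\nu}$ has infinitely many solutions. For $n=0$, Liouville's inequality bounds $\mu(\xi)$ by the degree of $\beta_0$, and Roth \cite{Roth} replaced this degree with 2. For $n\geq1$, the work of Baker and Fel'dman shows that $\mu(\xi)$ is finite (see Chapter 3 of \cite{Baker} or Chapter 9 of \cite{MiW}). Their bound is effective, but like Liouville's it grows with the degrees of the $\beta_k$.

A new method was introduced in 2026 by OpenAI \cite{OAI} to prove that $\mu(\pi)=2$. Liu, Jiang and Zhang \cite{LJZ} adapted it to logarithms of positive rational numbers. G.~V.~Chudnovsky obtained the best possible exponent for linear forms in 1 and such logarithms \cite{Ch2}, and proved \cite{Ch3} that $\mu(\log\alpha)\leq r(\alpha)+2$ for any positive algebraic $\alpha\neq1$, where $r(\alpha)$ is the rank of the group generated by the ratios of conjugates of $\alpha$. Homogeneous linear forms in logarithms of algebraic numbers, with integer coefficients, are studied in \cite{CC}. An algebraic coefficient in front of a logarithm is allowed in \cite{Ch1}, but unless the conjugate logarithms match, the degree enters the bound again: for $\xi=2^{1/d}\log2$ one obtains $\mu(\xi)\leq 2d$.

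\medskip

It is natural to ask whether $\mu(\xi)$ can be bounded independently of the coefficients, as in Roth's theorem. We show that it can.

\begin{Th}\label{thexp}
Let $\alpha_1,\ldots,\alpha_n$ be non-zero algebraic numbers, and let $r$ be the rank of the multiplicative group generated by all their conjugates. Let $\beta_0,\ldots,\beta_{n+1}$ be algebraic numbers such that
$$\xi=\beta_0+\beta_1\log\alpha_1+\ldots+\beta_n\log\alpha_n+\beta_{n+1}\pi$$
is real and irrational. Then $\mu(\xi)\leq r+3$. If $\beta_0\in\Q$ then $\mu(\xi)\leq r+2$.
\end{Th}

When the $\alpha_k$ are rational we have $r\leq n$. For instance
$$\mu(\beta\log2)\leq3\quad\mbox{ and }\quad\mu(\beta\log2+\beta'\log3)\leq4$$
for all non-zero real algebraic numbers $\beta$ and $\beta'$. As far as we know, no bound independent of the degree of $\beta$ was available even in the first example. The expected value of $\mu(\xi)$ is 2 in all cases, and we do not reach it in general. For some linear forms, however, the method gives the exact exponent.

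\begin{Th}\label{thfield}
Let $F\subset\R$ be a number field, and $(\phi_1,\ldots,\phi_f)$ a basis of $F$ over $\Q$. Let $\xi_1,\ldots,\xi_k$ be real numbers of the form \eqref{eqxi}, with all coefficients and all arguments of logarithms in $F$. Assume that $\phi_1,\ldots,\phi_f,\xi_1,\ldots,\xi_k$ are $\Q$-linearly independent. Then for any $\eps>0$ there exists $c>0$ such that
$$|a_1\phi_1+\ldots+a_f\phi_f+b_1\xi_1+\ldots+b_k\xi_k|\geq c\,H^{-(f+k-1)-\eps}$$
for all integers $a_i$, $b_j$, not all zero, of absolute value at most $H$.
\end{Th}

By Minkowski's convex body theorem, $f+k-1$ cannot be replaced with a smaller number. The case $k=0$ is contained in Schmidt's theorem \cite{Schmidt}, and the case $F=\Q$ is that of \cite{Ch2}. As in these results, the constant $c$ is not effective.

\bigskip

Let us describe the strategy. Starting from many very good approximations, the method of \cite{OAI} produces a non-zero determinant whose rows are jets at finitely many points. This determinant is small if the points fall into few classes, each class lying close to one leaf of a logarithmic foliation. Over a number field this has to be true at every embedding. For this purpose the set of points is enlarged in \cite{Ch3} and \cite{CC} by means of conjugates; the resulting exponent depends on the number of points, compared to the size of a class.

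Now let the coefficients lie in the ring of integers $\calO$ of a field of degree $d$. A box of side $R$ in $\calO$ has $R^d$ elements, but only about $R$ of them are integer multiples of a given one, so that $d$ would appear in the exponent. We avoid this by replacing $\mathbb{G}_m$ with the $d$-dimensional torus $\calO\otimes\mathbb{G}_m$, on which a point can be multiplied by any element of $\calO$. The same torus occurs in the proof of Baker's theorem due to Bertrand and Masser (see \cite{BM} and Chapter 4 of \cite{MiW}). Our points are taken in an $\calO$-module, which also keeps track of the constant terms, and on which the Galois group acts through coefficients and arguments simultaneously. All quantities to be compared are then powers of $R^d$, and $d$ cancels out.

\bigskip

Both theorems are special cases of a result stated in \S\ref{secstate} and proved in \S\ref{secproof}. The interpolation estimate we need is proved in full, by adapting the argument of \cite{OAI}. Further consequences are gathered in \S\ref{seccons}.

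\section{Statement of the general result}\label{secstate}

Let $\Qb\subset\C$ be the field of algebraic numbers, and $\mathcal{L}$ the $\Q$-vector space of all $\lambda\in\C$ such that $e^\lambda\in\Qb$. Baker's theorem (Theorem 2.1 of \cite{Baker}) asserts that the natural map $\Qb\oplus(\Qb\otimes_\Q\mathcal{L})\to\C$ is injective. Its image is the set of numbers \eqref{eqxi}, which we call {\em Baker periods}. Therefore such a number $\xi$ has a well-defined {\em symbol}
$$[\xi]=\Big(\beta_0,\ \sum_k\beta_k\otimes\alpha_k\Big)\ \in\ \mathbb{S}=\Qb\oplus(\Qb\otimes_\Z\Qb^*).$$
The map $\xi\mapsto[\xi]$ is $\Qb$-linear, with kernel $\Qb\pi$. We let $\sigma\in\Gal(\Qb/\Q)$ act on $\mathbb{S}$ by
$$\sigma\Big(\beta_0,\ \sum_k\beta_k\otimes\alpha_k\Big)=\Big(\sigma(\beta_0),\ \sum_k\sigma(\beta_k)\otimes\sigma(\alpha_k)\Big).$$
To a tuple $\Lambda=(\Lambda_1,\ldots,\Lambda_n)$ of Baker periods we attach two integers:
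\begin{itemize}
\item $\rho(\Lambda)$ is the dimension of the $\Qb$-subspace of $\mathbb{S}^n$ spanned by the finitely many tuples $(\sigma[\Lambda_1],\ldots,\sigma[\Lambda_n])$, $\sigma\in\Gal(\Qb/\Q)$;
\item $\kappa(\Lambda)$ is the dimension of the $\Q$-subspace of $\C/\Qb$ spanned by $\Lambda_1,\ldots,\Lambda_n$.
\end{itemize}
Throughout the paper, $\norm{\cdot}$ denotes the maximum norm.

\begin{Th}\label{thgal}
Let $\Lambda_1,\ldots,\Lambda_n$ be $\Q$-linearly independent Baker periods, and put $\rho=\rho(\Lambda)$, $\kappa=\kappa(\Lambda)$. Then for any $\eps>0$ there exists $c>0$ such that
$$|h_1\Lambda_1+\ldots+h_n\Lambda_n|\geq c\,\norm{h}^{1-\rho-\kappa-\eps}\quad\mbox{ for any }h\in\Z^n\setminus\{0\}.$$
\end{Th}

If the $\Lambda_j$ are algebraic then $\kappa=0$, and $\rho=n$ because the matrix of conjugates of $n$ linearly independent algebraic numbers has rank $n$. Theorem \ref{thgal} is then Schmidt's theorem \cite{Schmidt}. (For non-real numbers, one applies it to ${\rm Re}\,\Lambda_j+\zeta\,{\rm Im}\,\Lambda_j$, where $\zeta$ is a real algebraic number outside the field generated by these real and imaginary parts.) If $\Lambda_j=\log\alpha_j$ with $\alpha_j>0$ then $\kappa=n$, $\rho$ is the rank of the group generated by the conjugates of $(\alpha_1,\ldots,\alpha_n)$, and we recover the main result of \cite{CC}. The pair $(\log\alpha,1)$ gives the bound of \cite{Ch3}.

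\begin{proof}[Proof of Theorems \ref{thexp} and \ref{thfield}]
In the setting of Theorem \ref{thexp}, let $\Lambda=(\xi,1)$. Then $\kappa\leq1$, and Theorem \ref{thgal} yields $\mu(\xi)\leq\rho+1$. Let $\Gamma$ be the group generated by the conjugates of the $\alpha_k$. Each pair $(\sigma[\xi],\sigma[1])$ has the form $((x,g),(x',0))$ with $x,x'\in\Qb$ and $g\in\Qb\otimes\Gamma$, so that $\rho\leq r+2$. If $\beta_0\in\Q$ we have also $x=\beta_0x'$, and $\rho\leq r+1$.

In the setting of Theorem \ref{thfield}, let $\Lambda=(\phi_1,\ldots,\phi_f,\xi_1,\ldots,\xi_k)$. The image of its tuple of symbols under $\sigma$ depends only on the restriction of $\sigma$ to $F$. Hence $\rho\leq f$, and obviously $\kappa\leq k$.
\end{proof}

\section{Proof of the general result}\label{secproof}

The geometric part of the proof occupies \S\S\ref{subsecinter} to \ref{subseccurve}; it involves no arithmetic. The points are constructed in \S\ref{subsecpoints}, the determinant in \S\ref{subsecdet}, and we estimate it in \S\ref{subsecest}.

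\subsection{An interpolation estimate}\label{subsecinter}

Let $N$, $m$, $\kappa$ be positive integers with $m\geq\kappa$. Let $\T=(\C^*)^N$, with Lie algebra $\C^N$, and denote by $z_1,\ldots,z_N,X_1,\ldots,X_m$ the coordinates on $\T\times\C^m$. We fix linear forms $\ell_1,\ldots,\ell_m$ on $\C^N$. At a point $(\zeta,x)\in\T\times\C^m$ we use the local coordinates $t_1,\ldots,t_N,u_1,\ldots,u_m$ defined by
\begin{equation}\label{eqcoord}
z_k=\zeta_k(1+t_k),\qquad X_i=x_i-\ell_i(\log(1+t))+u_i ,
\end{equation}
where $\log(1+t)$ is computed coordinatewise.

Let $v_0,w_0,w_1,\ldots,w_m$ be positive integers, and $\theta\in(0,1)$ a rational number. For $1\leq i\leq m$ we put $v_i=w_i/\theta$. We write $w\cdot I=w_1I_1+\ldots+w_mI_m$, and $|l|$ for the sum of the entries of a multi-index $l$. The {\em degree} of $z^lX^I$ is $w_0|l|+w\cdot I$, and the {\em weight} of $t^su^J$ is $v_0|s|+w\cdot J/\theta$. Let $\calP_D$ be the space of polynomials of degree at most $D$, and $\calJ_D$ the quotient of $\C[[t,u]]$ by the ideal generated by the monomials of weight at least $D$.

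\begin{Prop}\label{propinter}
Let $\calC$ be a non-empty finite subset of $\T\times\C^m$. Let $\eta\in(0,1]$ be rational, and put $\eps_1=\eta/(N+m)$. Assume that:
\begin{enumerate}
\item[$(i)$] $(1+\eta)\theta\leq1$ and $(\Card\calC)\,(1+2\eta)^{N+m}(w_0/v_0)^N\theta^{m-\kappa}<1$;
\item[$(ii)$] $w_0>Nv_0/\eps_1$, and $w_i>\big((N+m)w_{i-1}/(\eps_1\theta)\big)^{N+m}$ for $1\leq i\leq m$;
\item[$(iii)$] at most $\kappa-1$ of the forms $\ell_i$ vanish on the Lie algebra of any given non-trivial subtorus of $\T$;
\item[$(iv)$] two distinct points of $\calC$ with the same projection on $\T$ differ in each of the coordinates $X_1,\ldots,X_m$.
\end{enumerate}
Then the map $\calP_D\to(\calJ_D)^{\calC}$ given by Taylor expansion at the points of $\calC$ is surjective for infinitely many integers $D$.
\end{Prop}

This is a variant of Theorem 2.1 of \cite{OAI}, in which $N=1$; versions on tori of larger dimension appear in \cite{Ch1} and \cite{Ch2}. The proof below follows the plan of \cite{OAI}, which draws on Philippon's zero estimate \cite{Philippon} and on the relation between Seshadri constants and jets \cite{Demailly}.

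\subsection{Two lemmas on subvarieties}\label{subseclem}

The first lemma is taken from \cite{OAI}; we include its proof for the reader's convenience.

\begin{Lemma}\label{lemmult}
Give positive integer degrees $\varpi_1,\ldots,\varpi_p$ to the coordinates $x_1,\ldots,x_p$ of $\C^p$. Let $\partial_1,\ldots,\partial_p$ be commuting holomorphic vector fields on a Zariski open set $U$, linearly independent at each point, and let $\upsilon_1,\ldots,\upsilon_p,\eps_1,H$ be positive real numbers. Let $\mathcal{F}$ be a finite set of polynomials of degree at most $H$, and $Z$ an irreducible component, of codimension $k\geq1$, of their zero set in $U$. Assume that $\partial^af$ vanishes on $Z$ whenever $f\in\mathcal{F}$ and $a\in\N^p$ satisfies $\sum_j\upsilon_ja_j<\eps_1H$.

If $(\partial/\partial x_j)_{j\in A}$ and $(\partial_j)_{j\in B}$ both induce bases of the normal space of $Z$ at a general point, then
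$$\prod_{j\in A}\varpi_j\leq k!\,\eps_1^{-k}\prod_{j\in B}\upsilon_j .$$
\end{Lemma}

\begin{proof}
Let $P$ be a general point of $Z$, and $S$ the affine subspace through $P$ on which the $x_j$, $j\notin A$, are constant. It is transverse to $Z$, and $P$ is an isolated zero of $\mathcal{F}$ in $S$.

Starting from $Z$, follow the flows of the $\partial_j$, $j\in B$, during times $y_j$. Together with coordinates on $Z$, the $y_j$ make up local coordinates at $P$. By assumption, the expansion of any $f\in\mathcal{F}$ involves only monomials $y^a$ with $\sum_{j\in B}\upsilon_ja_j\geq\eps_1H$. The $y_j$ restrict to local coordinates on $S$, and this property is preserved by restriction. Hence the ideal generated by $\mathcal{F}$ in the local ring of $S$ at $P$ has colength at least
\begin{equation}\label{eqlength}
\Card\Big\{a\in\N^B,\ \sum_{j\in B}\upsilon_ja_j<\eps_1H\Big\}\geq\frac{(\eps_1H)^k}{k!\prod_{j\in B}\upsilon_j};
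\end{equation}
indeed the cubes $a+[0,1)^B$ cover the corresponding real simplex.

Now $k$ general linear combinations of elements of $\mathcal{F}$ have an isolated zero at $P$ in $S$, of multiplicity at least \eqref{eqlength}. For $j\in A$ substitute $x_j=x_j(P)-1+s_j^{\varpi_j}$. We obtain $k$ polynomials of ordinary degree at most $H$, with $\prod_{j\in A}\varpi_j$ isolated zeros of this same multiplicity. By B\'ezout's inequality the sum of these multiplicities is at most $H^k$, and the lemma follows.
\end{proof}

\begin{Lemma}\label{lemres}
Let $Z$ be an irreducible subvariety of $\T\times\C^m$, and $\ell$ a linear form on $\C^N$. Assume that $\dd X_i+\ell(\dd z/z)$ vanishes on the smooth locus of $Z$. Then $X_i$ is constant on $Z$, and $\ell$ is a linear combination of differentials of characters of $\T$ which are constant on $Z$.
\end{Lemma}

\begin{proof}
Write $\ell=\sum_sc_s\ell^{(s)}$, where the $c_s\in\C$ are $\Q$-linearly independent and $\ell^{(s)}$ has integer coefficients, so that it is the differential of a character $\chi_s$. Let $C\subset Z$ be an irreducible curve which meets the smooth locus. On its smooth projective model we have $\dd X_i+\sum_sc_s\,\dd\chi_s/\chi_s=0$. Taking residues gives $\sum_sc_s\,\ord_P\chi_s=0$ at any point $P$. Therefore the $\chi_s$ have no zeros or poles: they are constant on $C$, and so is $X_i$. This concludes the proof, since any two distinct points of $Z$ lie on an irreducible curve contained in $Z$.
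\end{proof}

\subsection{Proof of the interpolation estimate}\label{subseccurve}

We keep the assumptions of Proposition \ref{propinter}; notice that $(ii)$ implies $v_0<w_0<w_1<\ldots<w_m$. Given an irreducible curve $C\subset\T\times\C^m$, we let
$$\deg C=\sum_P\max_{k,i}\Big(0,\ -\frac{\ord_Pz_k}{w_0},\ -\frac{\ord_PX_i}{w_i}\Big),$$
where $P$ ranges over the smooth projective model of $C$. An element of $\calP_H$ has at most $H\deg C$ poles on this model. If $P$ lies above a point of $\calC$, we use the coordinates \eqref{eqcoord} at this point and put
$$m_P=\min_{k,i}\Big(\frac{\ord_Pt_k}{v_0},\ \frac{\ord_Pu_i}{v_i}\Big).$$
We denote by $m(C)$ the sum of all these numbers $m_P$.

\begin{Lemma}\label{lemcurve}
For any irreducible curve $C\subset\T\times\C^m$ we have $\deg C\geq(1+\eta)\,m(C)$.
\end{Lemma}

\begin{proof}
Let $\T_C$ be the smallest subtorus of $\T$ such that the projection of $C$ lies in one of its cosets. Let $\mathcal{I}$ be the set of indices $i$ such that $X_i$ is constant on $C$ and $\ell_i$ vanishes on $\Lie\T_C$.

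Suppose first that $\T_C$ is trivial and $\mathcal{I}\neq\emptyset$. By $(iv)$, the curve contains at most one point of $\calC$; we may assume it contains one, say $(\zeta,x)$. Some coordinate $X_j$ is non-constant on $C$, and $u_j=X_j-x_j$ on $C$. Counting the zeros and poles of this function gives $v_j\,m(C)\leq w_j\deg C$, and the result follows since $(1+\eta)\theta\leq1$.

In all other cases we have $\Card\mathcal{I}\leq\kappa-1$, by $(iii)$. We assume that $\deg C<(1+\eta)m(C)$, and seek a contradiction.

\smallskip

{\em Step 1: projection.} Let $N'=\dim\T_C$ and $m'=m-\Card\mathcal{I}$. Select $N'$ of the coordinates $z_k$ so that the induced projection $\Lie\T_C\to\C^{N'}$ is an isomorphism, and use it to transport the restriction of $\ell_i$ to a linear form $\ell'_i$ on $\C^{N'}$. Let $U=(\C^*)^{N'}\times\C^{m'}$ have as coordinates the selected $z_k$, and the $X_i$ with $i\notin\mathcal{I}$. Let $C'$ and $\calC'$ be the images in $U$ of $C$ and $C\cap\calC$. At the points of $\calC'$ we define local coordinates as in \eqref{eqcoord}, using the forms $\ell'_i$. Along a branch of $C$ through a point of $\calC$ we have $\log(1+t)\in\Lie\T_C$, so that these local coordinates pull back to the previous ones.

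We consider on $U$ the commuting vector fields
$$E_k=z_k\frac{\partial}{\partial z_k}-\sum_{i\notin\mathcal{I}}\ell'_{i,k}\frac{\partial}{\partial X_i}\quad\mbox{ and }\quad\frac{\partial}{\partial X_i},$$
where the $\ell'_{i,k}$ are the coefficients of $\ell'_i$. We assign to them the costs $v_0$ and $v_i$ respectively, and add up costs in a composition. They do not increase the degree of a polynomial. In local coordinates they read $(1+t_k)\partial/\partial t_k$ and $\partial/\partial u_i$, so each of them lowers weights by at most its cost.

\smallskip

{\em Step 2: auxiliary polynomial.} Let $H$ be large. We ask for a polynomial $f$ in the coordinates of $U$, of degree at most $H$, whose expansion at each point of $\calC'$ has no term of weight less than $(1+2\eta)H$. As $H\to\infty$, the number of equations divided by the number of unknowns tends to
$$(\Card\calC')\,(1+2\eta)^{N'+m'}(w_0/v_0)^{N'}\theta^{m'},$$
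which is less than 1 by $(i)$. So there is a solution $f\neq0$. Any derivative of $f$ of cost at most $\eta H$ has order at least $(1+\eta)Hm_P$ at each $P$ above $\calC$, and at most $H\deg C<(1+\eta)H\,m(C)$ poles on the model of $C$. Hence it vanishes on $C'$.

For $0\leq j\leq N+m$, let $V_j$ be the zero set in $U$ of the derivatives of $f$ of cost at most $j\eps_1H$. Each $V_j$ contains $C'$. Starting from $j=N+m$, choose irreducible components $Z_j$ of $V_j$ such that $C'\subset Z_{N+m}\subset\ldots\subset Z_0$. Their dimensions lie between 0 and $N+m-1$, so that $Z_j=Z_{j+1}$ for some $j$. Lemma \ref{lemmult} applies to $Z=Z_j$ and to the polynomials defining $V_j$.

\smallskip

{\em Step 3: conclusion.} Let $k\geq1$ be the codimension of $Z$. If all the $\partial/\partial X_i$ were tangent to $Z$ at a general point, the bases in Lemma \ref{lemmult} would consist of fields $\partial/\partial z$ and of fields $E$, respectively. This would give $k\leq N$ and $w_0^k\leq k!\,\eps_1^{-k}v_0^k$, which contradicts $(ii)$.

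So let $i\notin\mathcal{I}$ be the largest index such that $\partial/\partial X_i$ is not tangent to $Z$. This field belongs to a basis $A$ of the normal space made of coordinate fields. The kernel of the form $\omega=\dd X_i+\ell'_i(\dd z/z)$ is spanned by the fields $E$ and the $\partial/\partial X_{i'}$, $i'\neq i$. If $\omega$ did not vanish on $Z$, these fields would span the normal space, and we could extract from them a basis $B$. By maximality of $i$, all costs in $B$ would be at most $w_{i-1}/\theta$. Lemma \ref{lemmult} would then give $w_i\leq k!\,\eps_1^{-k}(w_{i-1}/\theta)^k$, which contradicts $(ii)$ again.

Therefore $\omega$ vanishes on $Z$. By Lemma \ref{lemres}, $X_i$ is constant on $C$, and $\ell'_i$ is a combination of differentials of characters which are constant on $C'$. By minimality of $\T_C$, these characters induce the trivial character on $\T_C$. Hence $\ell_i$ vanishes on $\Lie\T_C$, so that $i\in\mathcal{I}$. This is the desired contradiction.
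\end{proof}

\begin{proof}[Proof of Proposition \ref{propinter}]
Let $Q$ be a positive integer such that $Q/w_i$ and $Q/v_i$ are integers for $0\leq i\leq m$. The monomials of degree at most $Q$ embed $\C^{N+m}$ as an open subset of a projective variety $Y$; let $L$ be the hyperplane class on $Y$. The closure of a curve $C$ as above has $L$-degree $Q\deg C$.

Let $\mathfrak{a}$ be the sheaf of ideals on $Y$ which is trivial outside $\calC$, and whose completion at each point of $\calC$ is generated by the $t_k^{Q/v_0}$ and the $u_i^{Q/v_i}$. Let $Y'\to Y$ be the blow-up of $\mathfrak{a}$, with exceptional divisor $E$; we still denote by $L$ the pull-back of $L$. The strict transform of $C$ has $E$-degree $Q\,m(C)$. By Lemma \ref{lemcurve}, the class $L-(1+\eta)E$ has non-negative degree on it. The same holds for curves disjoint from $E$, and for contracted curves because $-E$ is relatively ample. Hence this class is nef. Since $L-\eta'E$ is ample for small rational $\eta'>0$, it follows that $L-E$ is ample (\cite{Laz}, Corollary 1.4.10).

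For $j$ sufficiently large we have $H^1(Y,\mathfrak{a}^j(jL))=H^1(Y',j(L-E))$ (\cite{Laz}, Lemma 5.4.24), and this group is zero by Serre's vanishing theorem. So $H^0(Y,jL)$ maps onto the sections of $\mathcal{O}_Y/\mathfrak{a}^j$. For large $j$, all elements of $H^0(Y,jL)$ come from forms of degree $j$ on the ambient projective space, hence from $\calP_{jQ}$. Finally, elements of $\mathfrak{a}^j$ have no term of weight less than $jQ$. This proves the proposition, with $D=jQ$.
\end{proof}

\subsection{Reductions}\label{subsecred}

We now prove Theorem \ref{thgal} by induction on $n$; the case $n=1$ is trivial since $\rho+\kappa\geq1$. If $\kappa=0$ the result is Schmidt's theorem. If $\rho=0$ then $\kappa=n$ and the numbers $\Lambda_j/\pi$ are algebraic, so that Schmidt's theorem applies again. From now on we assume $\kappa\geq1$ and $\rho\geq1$.

We are free to multiply $\Lambda$ by a positive integer, or by a matrix in ${\rm GL}_n(\Z)$. So we may assume that $\Lambda_j$ is algebraic for $j>\kappa$, and write
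\begin{equation}\label{eqLambda}
\Lambda_j=\beta_{j,0}+\sum_k\beta_{j,k}\lambda_k,\qquad e^{\lambda_k}=\alpha_k ,
\end{equation}
where the finite sum over $k$ is omitted if $j>\kappa$. Let $K\subset\C$ be a finite Galois extension of $\Q$ containing all $\alpha_k$, $\beta_{j,0}$ and $\beta_{j,k}$. We denote by $d$ its degree, by $G$ its Galois group, and by $\calO$ its ring of integers. Let $\Gamma\subset K^*$ be the group generated by the conjugates of the $\alpha_k$. Multiplying the $\lambda_k$ (and dividing the $\beta_{j,k}$) by the number of roots of unity in $K$, we may assume that $\Gamma$ is torsion-free. Multiplying $\Lambda$ by an integer, we may then assume that all coefficients in \eqref{eqLambda} belong to $\calO$.

Let $\nu>\rho+\kappa$, and write $h\cdot\Lambda=h_1\Lambda_1+\ldots+h_n\Lambda_n$. It is enough to prove that
\begin{equation}\label{eqsol}
|h\cdot\Lambda|\leq\norm{h}^{1-\nu}
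\end{equation}
has finitely many solutions $h\in\Z^n\setminus\{0\}$. We assume it has infinitely many. Restricting $h\mapsto h\cdot\Lambda$ to a sublattice of smaller rank yields a shorter tuple of independent Baker periods, for which $\rho$ and $\kappa$ are not larger. By induction, {\em any proper subspace of $\Q^n$ contains only finitely many solutions of \eqref{eqsol}.}

\subsection{Construction of the points}\label{subsecpoints}

Let us consider the free $\calO$-module
$$\calM=\calO^n\oplus(\calO\otimes_\Z\Gamma)^\kappa ,$$
on which $G$ acts as in \S\ref{secstate}; we have $\sigma(g\gamma)=\sigma(g)\sigma(\gamma)$ for $g\in\calO$ and $\gamma\in\calM$. The natural map $\calM\otimes_\calO\Qb\to\mathbb{S}^n$ is injective, and the tuple of symbols of $\Lambda$ is a non-zero element $\gamma_0$ of $\calM$. Therefore
$$\calM_0=\sum_{\sigma\in G}\calO\,\sigma(\gamma_0)$$
has rank $\rho$ over $\calO$, and rank $\rho d$ over $\Z$. We fix a $\Z$-basis of $\calM_0$. For an integer $R\geq1$, let $\calB_R$ be the set of elements whose coordinates in this basis lie in $\{0,\ldots,R-1\}$, so that $\Card\calB_R=R^{\rho d}$.

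We fix also a $\Z$-basis $(\omega_1,\ldots,\omega_d)$ of $\calO$. Put $N=\kappa d$, and index the coordinates of $\T=(\C^*)^N$ and of $\C^N$ by the pairs $(j,a)$ with $1\leq j\leq\kappa$ and $1\leq a\leq d$. Any $\gamma\in\calM$ can be written in a unique way as
$$\gamma=\Big(x_\gamma,\ \Big(\sum_{a=1}^d\omega_a\otimes z_{\gamma,j,a}\Big)_{1\leq j\leq\kappa}\Big)\quad\mbox{ with }x_\gamma\in\calO^n\mbox{ and }z_\gamma\in\Gamma^N\subset\T .$$
For $\sigma\in G$ we define a linear map $U^\sigma:\C^N\to\C^n$ by letting $U^\sigma(y)_j=\sum_a\sigma(\omega_a)y_{j,a}$ if $j\leq\kappa$, and $U^\sigma(y)_j=0$ otherwise. In what follows, $e^y$ and $\sigma(z)$ are computed coordinatewise.

The next lemma is the reason for introducing $\calM_0$. At every embedding, the number of classes is smaller than the number of points by a factor of order $R^d$.

\begin{Lemma}\label{lemclass}
There exists $c_1\geq1$ with the following property. For any $R\geq1$ and any $\sigma\in G$, the set $\calB_R$ can be split into at most $c_1R^{(\rho-1)d}$ classes, and one can attach a vector $V_c\in\C^n$ to each class $c$, and $y_\gamma\in\C^N$, $g_\gamma\in\C$ to each $\gamma\in c$, in such a way that
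\begin{equation}\label{eqclass}
e^{y_\gamma}=\sigma(z_\gamma),\qquad\sigma(x_\gamma)+U^\sigma(y_\gamma)=V_c+g_\gamma\Lambda
\end{equation}
and $\max(\norm{V_c},\norm{y_\gamma},|g_\gamma|)\leq c_1R$.
\end{Lemma}

\begin{proof}
The subgroup $\calM_\sigma=\calO\,\sigma^{-1}(\gamma_0)$ of $\calM_0$ has rank $d$. We take as classes the non-empty intersections of $\calB_R$ with the cosets of $\calM_\sigma$. There are $O(R^{(\rho-1)d})$ of them, since $\calM_0/\calM_\sigma$ is a finitely generated abelian group of rank $(\rho-1)d$.

Consider first an element $\gamma$ of $\calM_\sigma$. Then $\sigma(\gamma)=g\gamma_0$ for a unique $g\in\calO$. The $\sigma(\omega_a)$ make up a $\Z$-basis of $\calO$, so we may write $g\beta_{j,k}=\sum_an_{j,k,a}\,\sigma(\omega_a)$ with $n_{j,k,a}\in\Z$. Put $y'(\gamma)_{j,a}=\sum_kn_{j,k,a}\lambda_k$. The equality $\sigma(\gamma)=g\gamma_0$ means that $\sigma(x_{\gamma,j})=g\beta_{j,0}$ for any $j$, and that for $j\leq\kappa$,
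$$\sum_a\sigma(\omega_a)\otimes\sigma(z_{\gamma,j,a})=\sum_kg\beta_{j,k}\otimes\alpha_k=\sum_a\sigma(\omega_a)\otimes\prod_k\alpha_k^{n_{j,k,a}} .$$
Hence $e^{y'(\gamma)}=\sigma(z_\gamma)$, and Eq. \eqref{eqLambda} gives $\sigma(x_\gamma)+U^\sigma(y'(\gamma))=g\Lambda$. Both $g$ and $y'(\gamma)$ depend additively on $\gamma\in\calM_\sigma$.

Next, by choosing logarithms on a basis we obtain an additive map $y'':\calM_0\to\C^N$ such that $e^{y''(\gamma)}=\sigma(z_\gamma)$. Pick an element $\gamma_c$ in each class $c$, and put
$$V_c=\sigma(x_{\gamma_c})+U^\sigma(y''(\gamma_c)),\qquad y_\gamma=y''(\gamma_c)+y'(\gamma-\gamma_c)\quad\mbox{ for }\gamma\in c .$$
Then \eqref{eqclass} holds, with $g_\gamma$ defined by $\sigma(\gamma-\gamma_c)=g_\gamma\gamma_0$. The upper bounds follow from additivity, since $\gamma_c$ and $\gamma-\gamma_c$ have coordinates at most $R$ in absolute value.
\end{proof}

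\subsection{Construction of the determinant}\label{subsecdet}

Choose $\nu'$ with $\rho+\kappa<\nu'<\nu$. For a small rational $x>0$, put $\theta=1-x$ and $\theta'=\theta+x/\nu'$. Then $\nu(\theta'-\theta)>1-\theta$, and
$$(\theta'/\theta)^{\rho+\kappa}\,\theta=1+\Big(\frac{\rho+\kappa}{\nu'}-1\Big)x+O(x^2)<1 .$$
We may therefore fix $\theta$, $\theta'$, a real number $B$, a rational $\eta\in(0,1]$ and $\delta\in(0,1]$ such that
\begin{equation}\label{eqparam}
B>\theta'/\theta>1,\qquad(1+2\eta)B^{\rho+\kappa}\theta<1,\qquad\nu(\theta'-\theta)-(1-\theta)\geq\delta .
\end{equation}

Let $v_0$ be a positive integer, and let $m$ be a large integer; they will be specified at the end of the proof. Put
$$R=\lceil B^{m/d}\rceil\quad\mbox{ and }\quad w_0=Rv_0 .$$
Since $R^{\rho d}R^N=R^{(\rho+\kappa)d}\leq(2^dB^m)^{\rho+\kappa}$, Eq. \eqref{eqparam} shows that for $m$ large enough, assumption $(i)$ of Proposition \ref{propinter} holds for any set of $R^{\rho d}$ points. The first part of $(ii)$, namely $R>N(N+m)/\eta$, holds too.

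We now pick solutions $h_1,\ldots,h_m\in\Z^n$ of \eqref{eqsol}, one after the other, and put $w_i=\lceil\log\norm{h_i}\rceil$. By \S\ref{subsecred}, each $h_i$ can be taken arbitrarily large and outside any given finite union of proper subspaces of $\Q^n$. We may therefore require that:
\begin{itemize}
\item the second part of $(ii)$ holds, and $w_1$ is as large as we please;
\item any $\kappa$ of the vectors $(h_{i,1},\ldots,h_{i,\kappa})$ are linearly independent;
\item $h_i\cdot x_\gamma\neq h_i\cdot x_{\gamma'}$ for any $i$, whenever $\gamma,\gamma'\in\calB_R$ and $x_\gamma\neq x_{\gamma'}$.
\end{itemize}
For $\sigma\in G$ let $\ell_i^\sigma(y)=h_i\cdot U^\sigma(y)$, and let $\ell_i=\ell_i^{\rm Id}$. Let $\calC$ be the set of points
$$(z_\gamma,\ h_1\cdot x_\gamma,\ \ldots,\ h_m\cdot x_\gamma)\in\T\times\C^m,\qquad\gamma\in\calB_R .$$
By the third requirement these points are pairwise distinct, and $(iv)$ holds. If $y\in\Q^N$ and $\ell_i(y)=0$, then $\sum_{j\leq\kappa}h_{i,j}y_{j,a}=0$ for every $a$, because the $\omega_a$ are $\Q$-linearly independent. By the second requirement, if this happens for $\kappa$ values of $i$ then $y=0$. The Lie algebra of a non-trivial subtorus contains a non-zero rational vector, so $(iii)$ holds.

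Proposition \ref{propinter} now provides, for infinitely many $D$, a determinant $\Delta\neq0$ of the following form. Its rows are indexed by {\em all} triples $(\gamma,s,J)$ with $\gamma\in\calB_R$ and $v_0|s|+w\cdot J/\theta<D$. Its columns are indexed by some monomials $P=z^lX^I$ with $w_0|l|+w\cdot I\leq D$. The corresponding entry is the coefficient of $t^su^J$ in
\begin{equation}\label{eqentry}
z_\gamma^l\,(1+t)^l\prod_{i=1}^m\Big(h_i\cdot x_\gamma-\ell_i(\log(1+t))+u_i\Big)^{I_i} .
\end{equation}
In particular $\Delta\in K$. As $D\to\infty$, all other parameters being fixed, the size $M$ of $\Delta$ satisfies
\begin{equation}\label{eqM}
M\sim\frac{R^{\rho d}\,\theta^m\,D^{N+m}}{(N+m)!\ v_0^N\,w_1\ldots w_m}.
\end{equation}
We shall use repeatedly the bounds $R|l|\leq D/v_0$, $|s|\leq D/v_0$ and $|I|\leq D/w_1$.

\subsection{Estimates and end of the proof}\label{subsecest}

In this subsection we let
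$$\mathcal{E}=c_2\Big(\frac1{v_0}+\frac{\log(2R)}{w_1}\Big),$$
where $c_2$ is a sufficiently large constant. It depends only on $\nu$, $\theta$ and the data fixed in \S\S\ref{subsecred} and \ref{subsecpoints}; it is independent of $v_0$, $m$, $R$, $D$ and the $h_i$.

\begin{Lemma}\label{lemlow}
We have $\frac1d\sum_{\sigma\in G}\log|\sigma(\Delta)|\geq-\mathcal{E}MD$.
\end{Lemma}

\begin{proof}
As in \cite{OAI}, we first truncate the logarithms. Let $T_i=\lfloor v_i/v_0\rfloor$ with $v_i=w_i/\theta$, and let $G_i$ be the Taylor polynomial of degree $T_i$ of $\log(1+t)$, applied coordinatewise. All terms of $\ell_i(\log(1+t)-G_i(t))$ have weight greater than $v_i$. Adding this series to $u_i$, for each $i$, induces a unipotent automorphism of $\calJ_D$. Since $\Delta$ involves all the rows, it does not change if $\log(1+t)$ is replaced with $G_i(t)$ in the $i$-th factor of \eqref{eqentry}.

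There is a positive integer $q_0$, independent of $R$, such that $q_0^Rz_\gamma\in\calO^N$ for any $\gamma\in\calB_R$. Moreover $h_i\cdot x_\gamma$ and the coefficients of $\ell_i$ belong to $\calO$. After truncation, the column of $z^lX^I$ therefore has entries in $\calO$ once multiplied by
$$q_0^{R|l|}\prod_{i=1}^m{\rm lcm}(1,\ldots,T_i)^{I_i}\leq q_0^{R|l|}\prod_{i=1}^m4^{T_iI_i}\leq\exp\Big(\frac{D}{v_0}\Big(\log q_0+\frac{\log4}{\theta}\Big)\Big).$$
The lemma follows, since the norm of a non-zero element of $\calO$ is a non-zero integer.
\end{proof}

The upper bound follows the principle of Laurent's interpolation determinants \cite{Laurent}, in the form used in \cite{OAI} and \cite{CC}: once the rows are expanded in Taylor series, no Taylor coefficient can be used twice.

\begin{Lemma}\label{lemup}
For any $\sigma\in G$ we have, as $D\to\infty$,
$$\frac{\log|\sigma(\Delta)|}{MD}\leq-\delta+2\mathcal{E}+2c_1\big(6v_0(N+m)\big)^N\Big(\frac{\theta'}{B\theta}\Big)^m+o(1).$$
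\end{Lemma}

\begin{proof}
We use the classes and the notation of Lemma \ref{lemclass}, and put $\varrho=2(c_1R+1)$. Given a class $c$, a multi-index $J'\in\N^m$ and a column $P=z^lX^I$, consider the entire function
$$f_{c,J',P}(y)=\binom{I}{J'}\,e^{l\cdot y}\prod_{i=1}^m\big(h_i\cdot V_c-\ell_i^\sigma(y)\big)^{I_i-J'_i}=\sum_{k\in\N^N}F_{c,J',k}(P)\,(y/\varrho)^k ,$$
which is understood to be zero unless $J'\leq I$ coordinatewise. For $\norm{y}\leq\varrho$ we have $|e^{l\cdot y}|\leq e^{\varrho|l|}$ and $|h_i\cdot V_c-\ell_i^\sigma(y)|=O(Re^{w_i})$. Since $w\cdot I\leq D$, Cauchy's inequalities yield
\begin{equation}\label{eqF}
|F_{c,J',k}(P)|\leq\exp(D-w\cdot J'+\mathcal{E}D).
\end{equation}
We denote by $F_{c,J',k}$ the row vector made of these numbers, as $P$ varies.

Let $\gamma$ belong to the class $c$, and put $y=y_\gamma+\log(1+t)$. By Eq. \eqref{eqclass} we have $\sigma(z_\gamma)(1+t)=e^y$ and
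$$h_i\cdot\sigma(x_\gamma)-\ell_i^\sigma(\log(1+t))=h_i\cdot V_c-\ell_i^\sigma(y)+g_\gamma\,h_i\cdot\Lambda .$$
Hence the image of \eqref{eqentry} under $\sigma$ is equal to
$$\sum_{J'}f_{c,J',P}\big(y_\gamma+\log(1+t)\big)\prod_{i=1}^m(u_i+g_\gamma\,h_i\cdot\Lambda)^{J'_i}.$$
So the row $(\gamma,s,J)$ of $\sigma(\Delta)$ is a linear combination of the vectors $F_{c,J',k}$ with $J'\geq J$, $w\cdot J'\leq D$ and $k\in\N^N$. The coefficient of $F_{c,J',k}$ is
$$\binom{J'}{J}\prod_{i=1}^m(g_\gamma\,h_i\cdot\Lambda)^{J'_i-J_i}\ \times\ \Big(\mbox{coefficient of $t^s$ in }\big((y_\gamma+\log(1+t))/\varrho\big)^k\Big).$$
Now \eqref{eqsol} gives $|g_\gamma\,h_i\cdot\Lambda|\leq c_1Re^{\nu}e^{(1-\nu)w_i}$, and $\norm{y_\gamma+\log(1+t)}\leq\varrho/2$ if $\norm{t}\leq1/2$. Therefore this coefficient has absolute value at most
\begin{equation}\label{eqcoef}
2^{-|k|}\exp\big(-(\nu-1)\,w\cdot(J'-J)+\mathcal{E}D\big).
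\end{equation}
The product of the bounds \eqref{eqF} and \eqref{eqcoef} is $2^{-|k|/2}e^{2\mathcal{E}D}\,\Phi$, where
$$\Phi=2^{-|k|/2}\exp\big(D-w\cdot J'-(\nu-1)\,w\cdot(J'-J)\big).$$
We always have $\Phi\leq e^D$. Let us call the triple $(c,J',k)$ {\em low} if $w\cdot J'<\theta'D$ and $|k|<6D$. For any other triple we have $\Phi\leq e^{-\delta D}$. Indeed if $|k|\geq6D$ then $\Phi\leq(e/8)^D\leq e^{-D}$. If $w\cdot J'\geq\theta'D$ then, using $w\cdot J<\theta D$ and Eq. \eqref{eqparam},
$$\log\Phi\leq\big(1-\theta'-(\nu-1)(\theta'-\theta)\big)D=\big(1-\theta-\nu(\theta'-\theta)\big)D\leq-\delta D .$$

We expand $\sigma(\Delta)$ by multilinearity, choosing a triple $(c,J',k)$ for each row; the above bounds show that the resulting series converges absolutely. A term vanishes if two rows receive the same triple. In any other term, at most $S$ rows receive a low triple, where $S$ is the total number of low triples. For a given row, the sum of $2^{-|k|/2}$ over all possible $(J',k)$ is at most $(D+1)^m4^N$. Since $\delta\leq1$, we obtain
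$$|\sigma(\Delta)|\leq M!\,\big((D+1)^m4^N\big)^M\exp\big((2\mathcal{E}-\delta)MD+2SD\big).$$
The first two factors are $e^{o(MD)}$, by Eq. \eqref{eqM}. At last, Lemma \ref{lemclass} gives
$$S\leq(1+o(1))\,c_1R^{(\rho-1)d}\,\frac{(\theta'D)^m}{m!\,w_1\ldots w_m}\,(6D)^N ,$$
so that $S/M\leq c_1(6v_0(N+m))^N(\theta'/\theta)^mR^{-d}+o(1)$. Since $R^d\geq B^m$, this concludes the proof of Lemma \ref{lemup}.
\end{proof}

Let us now specify the parameters. We choose $v_0$ such that $c_2/v_0<\delta/12$. Since $\theta'<B\theta$, we can then choose $m$ as large as required in \S\ref{subsecdet}, and such that the third term in the bound of Lemma \ref{lemup} is less than $\delta/4$. This fixes $R$, and we choose $h_1,\ldots,h_m$ with $w_1$ so large that $\mathcal{E}<\delta/6$. Letting $D\to\infty$ in Lemmas \ref{lemlow} and \ref{lemup} yields
$$\delta\leq3\mathcal{E}+\delta/4<3\delta/4 ,$$
which is absurd. Hence \eqref{eqsol} has finitely many solutions, and Theorem \ref{thgal} is proved.

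\section{Consequences and related results}\label{seccons}

In \S\S\ref{subsecquot} and \ref{subsecindep} we fix non-zero algebraic numbers $\alpha_1,\ldots,\alpha_n$, define $r$ as in Theorem \ref{thexp}, and let
$$W=\Span_{\Qb}(1,\pi,\log\alpha_1,\ldots,\log\alpha_n).$$

\subsection{Quotients}\label{subsecquot}

\begin{Cor}\label{corquot}
Let $\xi,\xi'\in W\setminus\{0\}$ be such that $\xi/\xi'$ is real and irrational. Then
$$\mu(\xi/\xi')\leq\rho(\xi,\xi')+2\leq2r+4 .$$
\end{Cor}

This follows from Theorem \ref{thgal} applied to $(\xi,\xi')$: we have $\kappa\leq2$, and the conjugates of each symbol lie in a space of dimension $r+1$. For example $\mu(\beta\log3/\log2)\leq4$ for any non-zero real algebraic number $\beta$. For $\beta=1$ we have $\rho=1$, and we recover the bound $\mu(\log3/\log2)\leq3$ of \cite{Ch1}, which we do not improve.

\subsection{A criterion of linear independence over $\Qb$}\label{subsecindep}

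Roth's theorem is also a transcendence criterion, because its bound does not depend on the degree. Theorem \ref{thexp} can be used in the same way.

\begin{Cor}\label{corindep}
A real irrational number $\vartheta$ such that $\mu(\vartheta)>r+3$ does not belong to $W$.
\end{Cor}

A bound which grows with the degree of the coefficients gives this conclusion only for Liouville numbers. Corollary \ref{corindep} applies to $\sum_{j\geq0}2^{-k^j}$ for any integer $k\geq r+4$. It applies also, if $r\leq6$, to Champernowne's number $0.123456789101112\ldots$, whose irrationality exponent is 10 by a theorem of Amou \cite{Amou}. Thus this number is not a linear combination, with algebraic coefficients, of $1$, $\pi$ and the logarithms of six rational numbers.

\subsection{Dirichlet series with periodic coefficients}\label{subsecdir}

The integer $\rho$ may be much smaller than the estimate used for Theorem \ref{thexp}, because the Galois group acts on coefficients and arguments at the same time. Here is an example in which the number of logarithms plays no role.

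\begin{Cor}\label{cordir}
Let $f:\Z\to\Qb\cap\R$ be periodic with mean value zero, and let $t$ be the dimension of the $\Q$-vector space spanned by $1$ and the values of $f$. If $\xi=\sum_{k\geq1}f(k)/k$ is irrational, then $\mu(\xi)\leq t+1$.
\end{Cor}

\begin{proof}
Let $q$ be a period of $f$. Fourier inversion gives
$$\xi=-\frac1q\sum_{a=1}^qf(a)\sum_{\zeta}\zeta^{-a}\log(1-\zeta),$$
where $\zeta$ ranges over the $q$-th roots of unity other than 1. The symbol of each inner sum is invariant under $\Gal(\Qb/\Q)$. Hence $(\sigma[\xi],\sigma[1])$ is the image of $(1,\sigma f(1),\ldots,\sigma f(q))$ under a $\Qb$-linear map independent of $\sigma$. All these vectors satisfy the same rational linear relations, so they span a space of dimension at most $t$. Theorem \ref{thgal} applies to $(\xi,1)$, with $\rho\leq t$ and $\kappa\leq1$.
\end{proof}

For instance, let $\chi$ be a Dirichlet character of order $k\geq3$. If ${\rm Re}\,L(1,\chi)$ is non-zero then it is transcendental by Baker's theorem, and its irrationality exponent is at most $1+\varphi(k)/2$, whatever the conductor of $\chi$.

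\begin{thebibliography}{99}

\bibitem{Amou}
{\scshape M.~Amou} -- ``Approximation to certain transcendental decimal fractions by algebraic numbers'', \emph{J. Number Theory} \textbf{37} (1991), p.~231--241.

\bibitem{Baker}
{\scshape A.~Baker} -- \emph{Transcendental number theory}, Cambridge Univ. Press, 1975.

\bibitem{BM}
{\scshape D.~Bertrand {\normalfont \&} D.~Masser} -- ``Linear forms in elliptic integrals'', \emph{Invent. Math.} \textbf{58} (1980), p.~283--288.

\bibitem{Ch1}
{\scshape G.~V.~Chudnovsky} -- ``Irrationality exponents of logarithmic numbers: values, quotients, and graded approximation'', preprint arXiv:2610.28079, 2026.

\bibitem{Ch2}
{\scshape G.~V.~Chudnovsky} -- ``Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent'', preprint arXiv:2611.30820, 2026.

\bibitem{Ch3}
{\scshape G.~V.~Chudnovsky} -- ``Logarithms of algebraic numbers: the irrationality exponent and the rank of conjugate ratios'', preprint arXiv:2611.35134, 2026.

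\bibitem{CC}
{\scshape G.~V.~Chudnovsky {\normalfont \&} D.~V.~Chudnovsky} -- ``Linear forms in logarithms of algebraic numbers and the rank of conjugate tuples'', preprint arXiv:2611.39117, 2026.

\bibitem{Demailly}
{\scshape J.-P.~Demailly} -- ``Singular Hermitian metrics on positive line bundles'', in \emph{Complex algebraic varieties (Bayreuth, 1990)}, Lecture Notes in Math., no.~1507, Springer, 1992, p.~87--104.

\bibitem{Laurent}
{\scshape M.~Laurent} -- ``Sur quelques r\'esultats r\'ecents de transcendance'', \emph{Ast\'erisque} \textbf{198--200} (1991), p.~209--230.

\bibitem{Laz}
{\scshape R.~Lazarsfeld} -- \emph{Positivity in algebraic geometry I}, Ergebnisse der Math., no.~48, Springer, 2004.

\bibitem{LJZ}
{\scshape J.~Liu, K.~Jiang {\normalfont \&} P.~Zhang} -- ``Irrationality exponents of logarithms of positive rational numbers'', preprint arXiv:2610.10192, 2026.

\bibitem{OAI}
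{\scshape OpenAI} -- ``The irrationality exponent of $\pi$ is 2'', preprint, September 24, 2026, \texttt{github.com/openai/math}.

\bibitem{Philippon}
{\scshape P.~Philippon} -- ``Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs'', \emph{Bull. Soc. Math. France} \textbf{114} (1986), p.~355--383.

\bibitem{Roth}
{\scshape K.~F.~Roth} -- ``Rational approximations to algebraic numbers'', \emph{Mathematika} \textbf{2} (1955), p.~1--20.

\bibitem{Schmidt}
{\scshape W.~M.~Schmidt} -- ``Simultaneous approximation to algebraic numbers by rationals'', \emph{Acta Math.} \textbf{125} (1970), p.~189--201.

\bibitem{MiW}
{\scshape M.~Waldschmidt} -- \emph{Diophantine approximation on linear algebraic groups}, Grundlehren der Math. Wiss., no.~326, Springer, 2000.

\end{thebibliography}

\end{document}
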